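\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand*{\Qp}{\mathbf{Q}_p}
\newcommand*{\Zp}{\mathbf{Z}_p}
\newcommand*{\ZZ}{\mathbf{Z}}
\newcommand*{\QQ}{\mathbf{Q}}
\newcommand*{\OO}{\mathcal{O}}
\newcommand*{\calA}{\mathcal{A}}
\newcommand*{\calB}{\mathcal{B}}
\newcommand*{\calQ}{\mathcal{Q}}
\newcommand*{\calR}{\mathcal{R}}
\newcommand*{\calT}{\mathcal{T}}
\newcommand*{\calX}{\mathcal{X}}
\newcommand*{\nn}{\mathfrak{n}}
\newcommand*{\cH}{\mathrm{H}}
\newcommand*{\LA}{\mathrm{LA}}
\newcommand*{\Fil}{\mathrm{Fil}}
\newcommand*{\vp}{\mathrm{val}_p}
\newcommand*{\Col}{\operatorname{Col}}
\newcommand*{\Ext}{\operatorname{Ext}}
\newcommand*{\diag}{\operatorname{diag}}
\newcommand*{\res}{\operatorname{res}}
\newcommand*{\ev}{\operatorname{ev}}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
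\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Hodge filtrations in trianguline families]
{Iterated Gamma integrals and Hodge filtrations in trianguline families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\NumberTheoremsIn{subsection}

\begin{document}

\begin{abstract}
Perrin-Riou's explicit reciprocity law describes how the Hodge filtration of an extension of two characters varies $p$-adically with the characters. We prove a non-abelian version of this law, for trianguline $(\varphi,\Gamma)$-modules of any rank over $\Qp$. From rank $3$ on, no scalar factors can make the Hodge parameters analytic. For very ramified characters, we show that Perrin-Riou's factorials are replaced by iterated Gamma integrals. We deduce that the Hodge filtrations of sufficiently non-split ordinary representations approach an explicit universal flag as the conductor grows.
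\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $p$ be a prime number and let $D$ be a $(\phi,\Gamma)$-module over the Robba ring that is a successive extension of $n$ modules of rank one. Such modules move in $p$-adic analytic families, some members of which are potentially crystalline. In this article, we determine how the Hodge filtration of these members depends on their position in the family. For $n=2$, the answer is Perrin-Riou's explicit reciprocity law. For $n \geq 3$, the problem is no longer linear.

Here is the setting. A \emph{parameter} is a tuple $\delta=(\delta_1,\hdots,\delta_n)$ of continuous characters of $\Qp^\times$. It is \emph{regular} if $\delta_i(p)/\delta_j(p) \notin p^{\ZZ}$ for $i \neq j$, and the regular parameters form a rigid analytic space $\calT$. Let $\calR$ be the Robba ring. A \emph{triangular module} of parameter $\delta$ is a $(\phi,\Gamma)$-module over $\calR$ with a filtration whose graded pieces are identified with $\calR(\delta_1),\hdots,\calR(\delta_n)$. The triangular modules of regular parameter form a space $\calX$ over $\calT$. This is a variant of the space constructed by Colmez \cite{C08} for $n=2$ and by Chenevier \cite{Ch13} in general (see \cite{CMQ} for other reductive groups). Let $N$ be the group of unipotent upper triangular $n \times n$ matrices and let $\nn$ be its Lie algebra.

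We say that a regular parameter is \emph{classical} if $\delta_i(c)=c^{h_i}\eta_i(c)$, where $h_1>\cdots>h_n$ are integers and the $\eta_i$ are trivial on $1+p^m\Zp$ for some $m \geq 1$. A triangular module $D$ with such a parameter becomes crystalline over $\Qp(\mu_{p^m})$. In a suitably normalized basis of eigenvectors of Frobenius, the steps of its Hodge filtration are spanned by the last columns of a matrix $x \in N$, which we call the \emph{Hodge matrix} of $D$ (see \S\ref{hodge}). The map $D \mapsto x$ is a non-abelian Bloch-Kato logarithm, in the sense of Kim \cite{K09}, and the class of $x$ modulo diagonal conjugation is the Hodge parameter that Ding \cite{D25} recovers in the $p$-adic Langlands program. For $n=2$, Perrin-Riou's theorem \cite{PR94} takes the following form.

\begin{enonce*}{Theorem}
If $n=2$, there is an analytic function $\Col$ on $\calX$ whose value at a classical point with unramified $\eta_i$ is
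\[ \frac{(-1)^a}{(a-1)!} \cdot \frac{1-\beta}{\beta-p^{-1}} \cdot x_{12}, \qquad \text{where } a=h_1-h_2 \text{ and } \beta=\eta_1(p)/\eta_2(p). \]
\end{enonce*}

If $\eta_1/\eta_2$ is ramified, the Euler factor is replaced by a Gauss sum. The general form of the theory (\cite{PR94}, \cite{B03}, \cite{N14}) deals with extensions of a varying character by a fixed de Rham module. It accounts for the entries $x_{i,i+1}$ of the Hodge matrix. It does not account for $x_{13}$ when all three weights vary, because the submodule and the quotient of rank $2$ then both move through modules that are not de Rham. To our knowledge, the interpolation of the remaining entries was open, even for $n=3$. Our first result treats all the entries, at all the classical points (theorems \ref{colbij} and \ref{rh}).

\begin{enonce*}{Theorem A}
There is an isomorphism $(\delta,\Col) : \calX \to \calT \times \nn$. If $D$ is a classical point with Hodge matrix $x$, then $\Col(D)$ is the sum of the residues of $Q(T)(1+T)^{-2}dT$ in the open unit disk, where the matrix of rational functions $Q$ is the unique solution of an explicit finite Riemann-Hilbert problem with data $x$ at the $p^m$-th roots of unity.
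\end{enonce*}

When the characters are very ramified, there are better coordinates, in which the reciprocity law is a closed formula. Let $\zeta$ be a primitive $p^m$-th root of unity, let $k=\lfloor m/2 \rfloor$, and let $u_1<\cdots<u_n$ be integers that are distinct modulo $p^k$ (modulo $2^{k-1}$ if $p=2$). We say that $\delta$ is \emph{of type $u$} if
\[ \delta_i(c)=\zeta^{-(c-1)u_i} \cdot c^{s_i} \quad \text{for } c \in 1+p^{m-k}\Zp, \text{ with } |s_i| \leq 1. \]
The weights $s_i$ run through a closed polydisk, in which the classical weights are Zariski dense. Among the tuples of characters of $(\ZZ/p^m\ZZ)^\times$, the proportion of those that are of some type $u$ tends to $1$ with $m$. If $i_0<\cdots<i_r$, consider the iterated Gamma integral
\[ I(i_0,\hdots,i_r)=\int_{\tau_1>\cdots>\tau_r>0} \ \prod_{l=1}^r \tau_l^{\,h_{i_{l-1}}-h_{i_l}} \, e^{-(u_{i_l}-u_{i_{l-1}})\tau_l} \, \frac{d\tau_l}{\tau_l}. \]
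It is a rational number. The main result of this article is the following (theorems \ref{recip} and \ref{zbij}).

\begin{enonce*}{Theorem B}
Over the locus $\calT_u \subset \calT$ of parameters of type $u$, there is an isomorphism $(\delta,Z) : \calX|_{\calT_u} \to \calT_u \times \nn$ such that, at every classical point,
\[ x_{ij}=\sum_{i=i_0<\cdots<i_r=j} (-1)^r \, I(i_0,\hdots,i_r) \cdot Z_{i_0 i_1} \cdots Z_{i_{r-1} i_r}. \]
\end{enonce*}

The term with $r=1$ contains Perrin-Riou's factorial, since $I(i,j)=(a-1)!/(u_j-u_i)^a$ with $a=h_i-h_j$. When the conductor is large, the term with $r=j-i$ tends to be the dominant one. This has a consequence for individual Galois representations (theorem \ref{limit}).

\begin{enonce*}{Theorem C}
Fix $h_1>\cdots>h_n$ and $v \geq 0$. There is a constant $C$ with the following property. Let $L$ be a finite extension of $\Qp$ and let $\rho : G_{\Qp} \to \mathrm{GL}_n(\OO_L)$ be upper triangular, with a diagonal that is classical of weight $h$ and of type $u$, where $\vp(u_i-u_j) \leq v$ for $i \neq j$. Assume that the $n-1$ consecutive subquotients of rank $2$ of $\overline{\rho}$ are non-split extensions of distinct characters. Then for all $i<j$,
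\[ \left| \frac{x_{ij}}{x_{i,i+1} \cdots x_{j-1,j}} - \frac{I(i,i+1,\hdots,j)}{I(i,i+1) \cdots I(j-1,j)} \right|_p \leq C \cdot p^{-m/2}. \]
\end{enonce*}

Up to this error, the Hodge parameter of $\rho$ is thus determined by its weights and its inertial type. It depends neither on the extension classes in $\overline{\rho}$ nor on the lift $\rho$. For example, if $n=3$ and the weights are consecutive, then $x_{13}/x_{12}x_{23}$ is close to $(u_3-u_2)/(u_3-u_1)$. Our last result shows that the non-linear terms in theorem B cannot be avoided (theorem \ref{dense}).

\begin{enonce*}{Theorem D}
If $n \geq 3$, the classical points at which $x_{13}=0$ are Zariski dense in $\calX$. In particular, no nonzero function of $\delta$ turns $x_{13}$ into an analytic function by multiplication.
\end{enonce*}

Theorem A comes from a normal form for the matrix of $\phi$. It builds on the computation of $\cH^1(\calR(\delta))$ in \cite{C08} and \cite{Ch13}, and is analogous to the Birkhoff-Guenther form of a $q$-difference equation \cite{RSZ}. For theorem B, we restrict $D$ to a disk around $\zeta$ and show that the action of $\Gamma$ there is obtained by integrating the differential operator
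\[ t \, d/dt + t \cdot \diag(u_i) + \diag(s_i) + Z. \]
This is a Birkhoff standard form \cite{B13}, and the Hodge matrix turns out to be its connection matrix between $0$ and $\infty$. The estimates that we need are of the kind introduced by Tate and Sen (\cite{T67}, \cite{S80}). We pass from $\gamma-1$ to $\nabla=t\,d/dt$ with the operator $\nabla/(\gamma-1)$, as in \cite{B03} and \S 2.4 of \cite{BF17}. In rank one, the operator above is the one through which Dwork's theory produces the $p$-adic Gamma function \cite{Bo80}. Over the complex numbers, expansions of monodromy data in iterated integrals appear in \cite{BTL}.

We only treat the base field $\Qp$ and graded pieces of rank one. For parameters that are of no type $u$, such as the crystalline ones, we have theorem A but no formula as simple as that of theorem B. It would be interesting to find one, and to know whether theorem C has an analogue for irreducible representations.

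\section{Triangular $(\phi,\Gamma)$-modules}

In this chapter, we put the Frobenius map of a triangular module in normal form, and we deduce coordinates on $\calX$.

\subsection{Notation}
\label{nota}

Let $L$ be a finite extension of $\Qp$, which we enlarge when needed, and let $A$ be an affinoid $L$-algebra. Our reference for the Robba ring $\calR_A$, for $(\phi,\Gamma)$-modules over it and for their cohomology is \cite{KPX}. We omit the index if $A=L$. Write $\calR_A=\calR_A^+ \oplus \calR_A^-$, where $\calR_A^+$ and $\calR_A^-$ consist of the series in nonnegative and in negative powers of $T$. Let $t=\log(1+T)$. If $c \in \Zp \setminus \{0\}$, let $\gamma_c$ be the substitution $T \mapsto (1+T)^c-1$, so that $\phi=\gamma_p$ and $\Gamma=\{\gamma_c\}_{c \in \Zp^\times}$. If $\xi \in \mu_{p^\infty}$ and $f$ is meromorphic near $\xi-1$, let $f_\xi(t)=f(\xi e^t-1)$. We have $(\gamma_c f)_\xi(t)=f_{\xi^c}(ct)$.

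If $f \in \calR_A$ and $y \in \Zp$, let $\widehat{f}(y)=\res(f \cdot (1+T)^{-y-1}dT)$. By Amice's theorem, $f \mapsto \widehat{f}$ identifies $\calR_A/\calR_A^+$ with the space $\LA(\Zp,A)$ of locally analytic functions (see \S 2 of \cite{Ch13}). If $c \in \Zp^\times$, the transform of $\gamma_c f$ is $c^{-1}\widehat{f}(y/c)$. The transform of $\phi f$ is $\widehat{f}(y/p)$ on $p\Zp$ and $0$ elsewhere. If $f \in \phi^m(T)^{-a}\calR^+$, the residue theorem gives
\begin{equation}\label{resform}
\widehat{f}(y)=\sum_{\xi^{p^m}=1} \xi^{-y} \cdot \res_{t=0}\left(f_\xi(t) e^{-yt} dt\right).
\end{equation}
The space $\phi^m(T)^{-a}\calR^+/\calR^+$ therefore corresponds to the functions that are polynomial of degree $<a$ on each coset of $p^m\Zp$. Let $\calR_A^0$ be the set of $f \in \calR_A^-$ such that $\widehat{f}$ vanishes on $p\Zp$.

Let $\delta$ be a parameter with values in $A^\times$. We write $\delta(c)=\diag(\delta_i(c))$, and $\delta$ is regular if $1-p^\nu \delta_i(p)/\delta_j(p) \in A^\times$ for all $i<j$ and $\nu \in \ZZ$. The module $\calR_A(\delta_i)$ has a basis vector that each $\gamma_c$ multiplies by $\delta_i(c)$. Let $X(\delta)$ be the set of isomorphism classes of triangular modules $D$ over $\calR_A$ of parameter $\delta$. Isomorphisms are required to respect the filtration $D_1 \subset \cdots \subset D_n$ and the identifications $D_i/D_{i-1}=\calR_A(\delta_i)$. A basis of $D$ is \emph{adapted} if it lifts the given bases of the graded pieces. In an adapted basis, the matrix of $\gamma_c$ belongs to $N(\calR_A)\delta(c)$.

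\subsection{Normal forms}

We say that the $(i,j)$ entry of a matrix has \emph{height} $j-i$. Let $\calB$ be a commutative ring with an endomorphism $\sigma$, let $b=\diag(b_i)$ with $b_i \in \calB^\times$, and let $\sigma_{ij}=(b_i/b_j) \cdot \sigma$. Let $V$ be an abelian group, with additive maps $\mu_{ij} : V \to \calB$ for $i<j$. Let $Q : \nn(V) \to \nn(\calB)$ be a map such that $Q(z)_{ij}-\mu_{ij}(z_{ij})$ only depends on the entries of $z$ of height $<j-i$.

\begin{lemm}
\label{normal}
Assume that $(f,z) \mapsto (\sigma_{ij}-1)f+\mu_{ij}(z)$ is a bijection from $\calB \times V$ to $\calB$ for all $i<j$. If $P \in N(\calB)b$, there is a unique pair $(g,z) \in N(\calB) \times \nn(V)$ such that $g^{-1}P\sigma(g)=(1+Q(z))b$.
\end{lemm}

\begin{proof}
Write $P=(1+q)b$. The $(i,j)$ entry of $g^{-1}P\sigma(g)b^{-1}$ is the sum of $q_{ij}+(\sigma_{ij}-1)g_{ij}$ and of a polynomial with integer coefficients in the entries of smaller height of $q$, $g$ and $b\sigma(g)b^{-1}$. The equation therefore determines $g_{ij}$ and $z_{ij}$, by induction on the height.
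\end{proof}

\begin{lemm}
\label{phiminus}
Let $\alpha \in A^\times$ be such that $1-p^\nu\alpha \in A^\times$ for all $\nu \in \ZZ$.
\begin{enumerate}
\item The map $\alpha\phi-1$ is bijective on $\calR_A^+$.
\item Every $q \in \calR_A$ can be written in a unique way as $(\alpha\phi-1)f+z$, with $f \in \calR_A$ and $z \in \calR_A^0$.
\item If $A=L$ and $q \in \phi^m(T)^{-a}\calR^+$ with $m \geq 1$, then $f \in \phi^{m-1}(T)^{-a}\calR^+$.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $\calR_A^+=\oplus_{j<\nu} At^j \oplus T^\nu\calR_A^+$. The map $\alpha\phi-1$ multiplies $t^j$ by a unit, and $\sum_{i \geq 0}(\alpha\phi)^i$ converges on $T^\nu\calR_A^+$ if $\nu \gg 0$. This proves (1).

By (1), item (2) amounts to saying that there is a unique $F \in \LA(\Zp,A)$ such that $\alpha F(y)-F(py)=\widehat{q}(py)$ for all $y \in \Zp$. If $\widehat{q}(py)=\sum_j q_j y^j$ near $0$, then necessarily $F(y)=\sum_j (\alpha-p^j)^{-1}q_j y^j$ near $0$, and this series converges since the $(\alpha-p^j)^{-1}$ are bounded. The relation $F(y)=\alpha^{-1}(F(py)+\widehat{q}(py))$ then extends $F$ to $\Zp$ in a unique way. If $\widehat{q}$ is polynomial of degree $<a$ on the cosets of $p^m\Zp$, these formulas show that $F$ is polynomial of degree $<a$ on the cosets of $p^{m-1}\Zp$, which is (3).
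\end{proof}

Applying the lemma to the $p^{-\nu}\alpha$, we see that $\alpha\phi-1$ is bijective on $\calR^+[1/t]$ and injective on $\calR[1/t]$.

\subsection{The Coleman map}
\label{coleman}

Let $\delta$ be regular and take $D \in X(\delta)$. By lemmas \ref{normal} and \ref{phiminus}, $D$ has a unique adapted basis in which the matrix of $\phi$ is $(1+Q)\delta(p)$ with $Q \in \nn(\calR_A^0)$.

\begin{defi}
We call $Q$ the \emph{normal form} of $D$, and we let $\Col(D)=\widehat{Q}(1) \in \nn(A)$.
\end{defi}

By uniqueness, $\Col$ commutes with base change in $A$, and $D$ has no nontrivial automorphism. The next result is essentially contained in \cite{C08} and \cite{Ch13}.

\begin{prop}
\label{ranktwo}
If $n=2$ and $\varepsilon=\delta_1/\delta_2$, then $\cH^0(\calR_A(\varepsilon))=\cH^2(\calR_A(\varepsilon))=0$, and $\Col$ is an $A$-linear isomorphism from $X(\delta)=\cH^1(\calR_A(\varepsilon))$ to $A$.
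\end{prop}

\begin{proof}
By lemma \ref{phiminus}, $\phi-1$ is injective on $\calR_A(\varepsilon)$, and its cokernel is identified with $(\calR_A^+ \oplus \calR_A^0)/\calR_A^+=\LA(\Zp^\times,A)$. The element $\gamma_c$ acts on this space by $F(y) \mapsto \varepsilon(c)c^{-1}F(y/c)$. The group $\cH^1$ is the space of invariants, which is free with basis $\varepsilon(y)/y$. The group $\cH^2$ is the space of coinvariants. Dividing by $\varepsilon(y)/y$ turns the action into the action by translations, and $F(y) \mapsto F(y+1)-F(y)$ is onto on $\LA(\Zp,A)$, as one sees on Mahler expansions. Hence $\cH^2=0$.
\end{proof}

Fix $D' \in X(\delta_1,\hdots,\delta_{n-1})$. The $D \in X(\delta)$ such that $D_{n-1} \simeq D'$ form the module $\Ext^1(\calR_A(\delta_n),D')$. By proposition \ref{ranktwo}, the $E_i=\Ext^1(\calR_A(\delta_n),D'_i)$ give a filtration of this module, and $E_i/E_{i-1}=X(\delta_i,\delta_n)$. Suppose that we are given maps $F : X(\delta) \to \nn(A)$, for $\delta$ and for its subsequences. We say that $F$ is \emph{filtered} if
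\begin{enumerate}
\item the upper left block of size $n-1$ of $F(D)$ is $F(D_{n-1})$;
\item for fixed $D'$, the last column of $F(D)$ is a linear function of the class of $D$;
\item if this class is in $E_i$, then $F(D)_{jn}=0$ for $j>i$, and $F(D)_{in}$ is the value of $F$ on its image in $X(\delta_i,\delta_n)$.
\end{enumerate}
By induction on $n$, a filtered map that is bijective in rank $2$ is bijective.

\begin{theo}
\label{colbij}
If $\delta$ is regular, then $\Col : X(\delta) \to \nn(A)$ is a bijection.
\end{theo}

\begin{proof}
Complete the normalized basis of $D'$ into an adapted basis of $D$. In the equation of lemma \ref{normal}, only the last columns of $g$ and $z$ are then unknown. They solve an upper triangular linear system, whose right hand side is the last column of $q$ and whose diagonal terms are those of the rank $2$ case. The map $\Col$ is therefore filtered, and we conclude with proposition \ref{ranktwo}.
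\end{proof}

The functor of triangular modules of regular parameter is thus represented by a rigid space $\calX$, which is isomorphic to $\calT \times \nn$.

\section{Classical points}

In this chapter, we define the Hodge matrix and relate it to the Coleman map. We assume that $A=L$ and that $\delta$ is classical. Let $H=\diag(h_i)$ and $\eta(c)=\diag(\eta_i(c))$, let $m \geq 1$ be such that $\eta$ is trivial on $1+p^m\Zp$, and fix a primitive $p^m$-th root of unity $\zeta \in L$.

\subsection{Hodge matrices}
\label{hodge}

Take $x \in N(L)$. If $\xi \in \mu_{p^\infty}$ has order $\geq p^m$, write $\zeta=\xi^c$ with $c \in \Zp$, and let $x(\xi)=\eta(c)x\eta(c)^{-1}$. This does not depend on the choice of $c$, and it is constant on the conjugates of $\xi$ over $L$. By Lazard's interpolation theorem \cite{L62}, there is a matrix $\widetilde{w} \in N(\calR^+)$ such that $\widetilde{w}_\xi \equiv x(\xi) \bmod t^{h_1-h_n}$ for all these $\xi$. The matrix $w=t^{-H}\widetilde{w}t^H \in N(\calR^+[1/t])$ then satisfies
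\begin{equation}\label{coset}
w_\xi \in t^{-H}x(\xi)t^H \cdot N(L(\xi)\dcroc{t}).
\end{equation}

Let $e=(e_1,\hdots,e_n)$ be the basis of $\oplus_i \calR(\delta_i)$, and let $D(x)$ be the $\calR$-submodule of $\oplus_i \calR(\delta_i)[1/t]$ with basis $ew$. Any $w \in N(\calR[1/t])$ that satisfies (\ref{coset}) for all $\xi$ of large order gives the same module. The matrix of $\gamma_c$ in the basis $ew$ is $w^{-1}\delta(c)\gamma_c(w)$. Since $x(\xi)=\eta(c)x(\xi^c)\eta(c)^{-1}$, this matrix has no pole at $\xi-1$ as soon as $\xi^c$ has order $\geq p^m$. Hence $D(x) \in X(\delta)$.

This is Berger's construction \cite{B08} of the $(\phi,\Gamma)$-module attached to a filtered module. The vectors $t^{-h_i}e_i$ form a basis of $D(x)[1/t]$ on which $\gamma_c$ acts by $\eta(c)$, so that $D(x)$ is crystalline over $\Qp(\mu_{p^m})$. By (\ref{coset}), in the basis $(\phi^{-m}(t^{-h_i}e_i))_i$ and at the embedding given by $\zeta$, the space $\Fil^{-h_j}$ is spanned by the columns $j,\hdots,n$ of $x$.

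\begin{prop}
\label{expbij}
The map $x \mapsto D(x)$ is a bijection from $N(L)$ to $X(\delta)$.
\end{prop}

\begin{proof}
Fix the upper left blocks $x'$ and $w'$ of $x$ and $w$. Condition (\ref{coset}) is then a linear relation between the last columns of $x$ and $w$, so that the class of $D(x)$ in $\Ext^1(\calR(\delta_n),D(x'))$ is a linear function of $(x_{jn})_{j<n}$. If $x_{jn}=0$ for $i<j<n$, this class lies in $E_i$, and its image in $X(\delta_i,\delta_n)$ is the module attached to $x_{in}$. We are thus reduced to $n=2$, where we have a linear map between two lines. If $D(x)$ is split, then $(\alpha\phi-1)w_{12} \in (\alpha\phi-1)\calR$, where $\alpha=\delta_1(p)/\delta_2(p)$. Since $\alpha\phi-1$ is injective on $\calR[1/t]$, we get $w_{12} \in \calR$ and $x_{12}=0$.
\end{proof}

We call $x$ the \emph{Hodge matrix} of $D(x)$. Changing $m$, $\zeta$ or the bases of the graded pieces conjugates it by a diagonal matrix. The ratios $x_{ij}/(x_{i,i+1}\cdots x_{j-1,j})$ do not depend on these choices.

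\subsection{A finite Riemann-Hilbert problem}

Let $\calQ$ be the set of $Q \in \nn(\calR^0)$ such that $\phi^m(T)^{h_i-h_j}Q_{ij}$ is a polynomial for all $i<j$. It is a finite dimensional space of matrices of rational functions. If $Q \in \calQ$, let $P=(1+Q)\delta(p)$. There are unique matrices $w^Q_\xi \in N(L\dpar{t})$, for $\xi \in \mu_{p^m}$, such that
\[ w^Q_\xi(t) \cdot P_\xi(t)=\delta(p) \cdot w^Q_{\xi^p}(pt). \]
Indeed, this equation determines $w^Q_1$ coefficient by coefficient because $\delta$ is regular, and it then gives the other matrices.

\begin{theo}
\label{rh}
If $x \in N(L)$, there is a unique $Q \in \calQ$ such that
\[ w^Q_\xi \in t^{-H}x(\xi)t^H \cdot N(L\dcroc{t}) \quad \text{for all $\xi$ of order $p^m$.} \]
It is the normal form of $D(x)$, so that $\Col(D(x))=\sum_{\xi^{p^m}=1}\res_{T=\xi-1}\left(Q \cdot (1+T)^{-2}dT\right)$.
\end{theo}

\begin{proof}
Let $w$ be as in \S\ref{hodge}. The $(i,j)$ entry of $w^{-1}\delta(p)\phi(w)$ lies in $t^{h_j-h_i}\calR^+$ and has no pole at the roots of unity of order $>p^m$. It therefore lies in $\phi^m(T)^{h_j-h_i}\calR^+$. By (3) of lemma \ref{phiminus} and induction on the height, the matrix $g$ that puts it in normal form satisfies $g_{ij} \in \phi^{m-1}(T)^{h_j-h_i}\calR^+$, and the normal form $Q$ is in $\calQ$. We have $w^Q_\xi=(wg)_\xi$, and $g$ has no pole at the roots of unity of order $p^m$. Hence $Q$ has the required property.

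Conversely, let $Q \in \calQ$ have this property. By lemma \ref{normal} with $\calB=\calR^+[1/t]$ and $V=0$, there is a $w \in N(\calR^+[1/t])$ such that $wP=\delta(p)\phi(w)$. We have $w_\xi=w^Q_\xi$ for $\xi \in \mu_{p^m}$, so that (\ref{coset}) holds for $\xi$ of order $p^m$. It then holds for $\xi$ of larger order by induction, since $P$ has no pole there. Hence $ew$ is an adapted basis of $D(x)$ in which the matrix of $\phi$ is $P$, and $Q$ is the normal form of $D(x)$.
\end{proof}

\subsection{The case of rank two}

Assume that $n=2$. We write $x$ and $w$ for $x_{12}$ and $w_{12}$, and we let $a=h_1-h_2$ and $\chi=\eta_1/\eta_2$ and $\alpha=p^a\chi(p)$. In the basis of \S\ref{hodge}, the matrix of $\phi$ is $(1+q)\delta(p)$ with $q_{12}=(\alpha\phi-1)w$.

\begin{prop}
\label{gauss}
If $\chi$ has conductor $p^{m-v}>1$, then
\[ \Col(D(x))=\frac{(-1)^a}{(a-1)!} \cdot \chi(p)^{-v} \, G(\chi) \cdot x, \quad \text{where } G(\chi)=\sum_{c \in (\ZZ/p^{m-v}\ZZ)^\times}\chi(c)^{-1}\zeta^{-cp^v}. \]
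\end{prop}

\begin{proof}
The rule $x(\xi)=\chi(c)x(\xi^c)$ extends the definition of $x(\xi)$ to all $\xi$ of order $\geq p^{m-v}$. Choose $w$ with polar part $x(\xi)t^{-a}$ at these points and with no other pole. Then $q_{12}$ only has poles at the $\xi=\zeta^{cp^v}$ with $c \in \Zp^\times$, with polar parts $-\chi(cp^v)^{-1}x \cdot t^{-a}$. Since $\chi$ is primitive, (\ref{resform}) shows that $\widehat{q}_{12}$ vanishes on $p\Zp$. By (1) of lemma \ref{phiminus}, we then have $\Col(D(x))=\widehat{q}_{12}(1)$, which is given by (\ref{resform}).
\end{proof}

\begin{rema}
If $\chi$ is unramified, take $m=1$ and let $\beta=\chi(p)$. The function $\widehat{q}_{12}$ vanishes on $p\Zp$ if we give $w$ the polar part $x_0t^{-a}$ at $T=0$, where $x_0=(p-1)x/(p\beta-1)$. We find $\Col(D(x))=(-1)^{a-1}(x-x_0)/(a-1)!$, which is the formula recalled in the introduction.
\end{rema}

\section{Very ramified parameters}

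In this chapter, we attach a differential operator to a triangular module of type $u$, and we prove theorem B.

\subsection{A disk around $\zeta$}

Let $\zeta \in L$ be a primitive $p^m$-th root of unity, with $m \geq 2$ ($m \geq 4$ if $p=2$). Let $k=\lfloor m/2 \rfloor$ and $\ell=m-k$. Let $c_0=1+p^\ell$ and $\lambda=\log c_0$ and $\gamma=\gamma_{c_0}$. Let $\omega=p^{-1/(p-1)}$, and choose once and for all $r_0 \in p^{\QQ}$ with $1/p<r_0<\omega$ ($1/4<r_0<\omega$ if $p=2$). Let $R=r_0p^k$. We have $|\lambda|=p^{-\ell}<r_0$, and the condition that we imposed on the integers $u_i$ implies that $|u_i-u_j|R>1$ for $i \neq j$.

A parameter with values in $A^\times$ is of type $u$ if $\delta_i(c)=\zeta^{-(c-1)u_i}c^{s_i}$ on $1+p^\ell\Zp$, with $s_i \in A$ power-bounded. We choose a Banach algebra norm on $A$ for which $\|s_i\| \leq 1$.

Let $\calA$ be the ring of power series in $t$ over $A$ that converge for $|t| \leq R$, with its Gauss norm. If $y \in p^k\Zp$, then $e^{yt} \in \calA$ and $\|e^{yt}-1\| \leq r_0$. Write $[y]$ for the element of the group ring $\calA[\Qp]$ attached to $y \in \Qp$, and let
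\[ \calB=\calA[\Qp] \, / \, ([y]-\zeta^y e^{yt})_{y \in p^k\Zp}. \]
We have $\calB=\oplus_{y \in \Qp/p^k\Zp} [y]\calA$. We give $\calB$ the maximum of the norms of the coefficients, which is submultiplicative and independent of the choice of representatives. The formulas $\gamma(t)=c_0t$ and $\gamma([y])=[c_0y]$ define an isometric automorphism of $\calB$.

If $M \geq m$, let $|\cdot|_M$ denote the Gauss norm on the circle that contains the $\xi-1$ with $\xi$ of order $p^M$.

\begin{lemm}
\label{iota}
The substitution $T \mapsto [p^{m-M}]-1$ defines a ring homomorphism $\iota_M$ from the Laurent series that converge on this circle to $\calB$, and $\|\iota_M(f)\| \leq p|f|_M$. We have $\iota_M \circ \gamma=\gamma \circ \iota_M$ and $\iota_{M+1} \circ \phi=\iota_M$ and $\iota_M(t)=p^{m-M}t$.
\end{lemm}

\begin{proof}
Let $\tau=[p^{m-M}]-1$ and $K=p^{M-\ell}$, and let $\varpi=\zeta^{p^k}-1$. The radius of the circle is $|\varpi|^{1/K}$, and $|\varpi| \geq \omega > r_0$ and $|\varpi|>|p|$. We have $(1+\tau)^K=\zeta^{p^k}e^{p^kt}$ and $\|(1+\tau)^K-1-\tau^K\| \leq |p|$, so that $\tau^K=\varpi(1+f)$ with $\|f\|<1$. As $\|\tau\| \leq 1$, this gives $\|\tau^\nu\| \leq |\varpi|^{\lfloor \nu/K \rfloor}$ for all $\nu \in \ZZ$. All of this takes place in the Banach algebra $\calA[\tau]$, and the first assertion follows. The three formulas follow by continuity, the last one from $t=\lim_j p^{-j}((1+T)^{p^j}-1)$.
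\end{proof}

\subsection{The operator $\sigma-1$}

Let $u \in \ZZ$ be such that $|u|R>1$ and let $s \in A$ be such that $\|s\| \leq 1$. Consider the operator $\sigma=c_0^s \, e^{(c_0-1)ut} \cdot \gamma$ on $\calB$ and the operator $Y=\lambda(\nabla+s+ut)$ on $\calA$, where $\nabla=t\,d/dt$. We have $\|Y\| \leq r_0<\omega$. The family of operators $f(t) \mapsto c^se^{(c-1)ut}f(ct)$ is a one-parameter group with generator $\nabla+s+ut$, so that $\sigma=\exp(Y)$ on $\calA$. The series
\[ J=\frac{\exp(Y)-1}{Y}=\sum_{j \geq 0}\frac{Y^j}{(j+1)!} \]
satisfies $\|J-1\|<1$, and is therefore an isometric automorphism of $\calA$.

\begin{prop}
\label{key}
Every $q \in \calB$ can be written in a unique way as $(\sigma-1)f+z \cdot J(1)$, with $f \in \calB$ and $z \in A$. We have $\|z\| \leq \|q\|$ and $\|f\| \leq p^3|u|^{-1}\|q\|$.
\end{prop}

\begin{proof}
The operator $\sigma$ permutes the summands $[y]\calA$ isometrically, and we treat each orbit separately.

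Suppose first that $y \notin p^k\Zp$. Let $j \geq 0$ be minimal such that $c=c_0^{p^j}$ satisfies $(c-1)y \in p^k\Zp$. We have
\[ \sigma^{p^j}([y]f(t))=\zeta^{(c-1)y} \cdot [y] \cdot c^s \, e^{(c-1)(u+y)t}f(ct). \]
The valuation of $(c-1)y$ is $\ell+\vp(y)$ if $j=0$ and $k$ if $j>0$. In both cases it is $<m$, so that $|\zeta^{(c-1)y}-1| \geq \omega$. The operator $f(t) \mapsto c^se^{(c-1)(u+y)t}f(ct)$ is at distance at most $r_0<\omega$ from the identity. Hence $\sigma^{p^j}-1$ is invertible on the sum of the summands in the orbit, with an inverse of norm $\leq \omega^{-1}$. The same holds for $\sigma-1$, whose inverse is $(1+\sigma+\cdots+\sigma^{p^j-1})(\sigma^{p^j}-1)^{-1}$.

On the summand $\calA$, we have $(\sigma-1)f+zJ(1)=J(Yf+z)$. The map $(f,z) \mapsto \lambda utf+z$ is an isometric bijection onto $\calA$, if we give the pair $(f,z)$ the norm $\max(|\lambda u|R\|f\|,\|z\|)$. The map $(f,z) \mapsto \lambda(\nabla+s)f$ has norm at most $(|u|R)^{-1}<1$. Their sum $(f,z) \mapsto Yf+z$ is therefore also an isometric bijection. Finally, $|\lambda|R=p^{k-\ell}r_0 \geq p^{-3}$.
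\end{proof}

Replacing $s$ with $s-\nu$ for $\nu \geq 0$, we see that $\sigma-1$ is injective on $\calB[1/t]$.

\subsection{The differential operator of a triangular module}
\label{defz}

Let $\delta$ be of type $u$. Let $U=\diag(u_i)$ and $S=\diag(s_i)$ and $E=\diag(\zeta^{-u_i}[u_i])$. We have
\[ b:=E^{-1}\delta(c_0)\gamma(E)=\diag(c_0^{s_i}e^{(c_0-1)u_it}). \]
The operator $\sigma_{ij}=(b_i/b_j)\gamma$ is that of the previous section, for $u_i-u_j$ and $s_i-s_j$. We denote by $Y_{ij}$ and $J_{ij}$ the corresponding operators. If $Z \in \nn(A)$, let $\nabla_Z=\nabla+tU+S+Z$, acting on the column vectors $\calA^n$.

\begin{lemm}
\label{model}
The series $\exp(\lambda\nabla_Z)$ converges, and is equal to $(1+Q(Z))b \cdot \gamma$ for some $Q(Z) \in \nn(\calA)$. The difference $Q(Z)_{ij}-\lambda Z_{ij}J_{ij}(1)$ is a linear combination of the products $(\lambda Z_{i_0i_1})\cdots(\lambda Z_{i_{r-1}i_r})$, where $i=i_0<\cdots<i_r=j$ and $r \geq 2$, with coefficients in $\calA$ of norm $\leq r_0^{-r}$.
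\end{lemm}

\begin{proof}
Expand $(\lambda\nabla_0+\lambda Z)^\nu/\nu!$. A nonzero term contains $r<n$ factors $\lambda Z$, and its coefficient has norm $\leq r_0^{\nu-r}/|\nu!|$. This gives the convergence and the bound. By Leibniz's rule, $\exp(\lambda\nabla_Z)$ is semilinear with respect to $\exp(\lambda\nabla)=\gamma$, and we have $\exp(\lambda\nabla_0)=b\gamma$. By Duhamel's formula, which is an identity of power series in $\lambda$, the part of $\exp(\lambda\nabla_Z)\exp(-\lambda\nabla_0)$ that is linear in $Z$ is $\int_0^\lambda \exp(\mu\nabla_0)Z\exp(-\mu\nabla_0)d\mu$. Its $(i,j)$ entry is $Z_{ij}\int_0^\lambda \exp(\mu Y_{ij}/\lambda)(1)d\mu=\lambda Z_{ij}J_{ij}(1)$.
\end{proof}

Take $D \in X(\delta)$, and let $P$ and $G$ be the matrices of $\phi$ and $\gamma$ in an adapted basis. For $M \gg 0$, let
\[ G_M=E^{-1} \cdot \delta(p)^{m-M}\iota_M(G)\delta(p)^{M-m} \cdot \gamma(E) \in N(\calB)b. \]
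By proposition \ref{key} and lemma \ref{model}, we can apply lemma \ref{normal} to $G_M$.

\begin{defi}
Let $Z(D)$ be the unique $Z \in \nn(A)$ for which there is a $g \in N(\calB)$ such that $g^{-1}G_M\gamma(g)=(1+Q(Z))b$.
\end{defi}

A change of adapted basis replaces $G_M$ with $g^{-1}G_M\gamma(g)$ for some $g \in N(\calB)$, if $M \gg 0$. Applying $\iota_{M+1}$ to the relation $\phi(G)=P^{-1}G\gamma(P)$ shows that $G_M=g^{-1}G_{M+1}\gamma(g)$, with $g=E^{-1}\delta(p)^{m-M-1}\iota_{M+1}(P)\delta(p)^{M-m}E \in N(\calB)$. The matrix $Z(D)$ therefore depends neither on the basis nor on $M$. By uniqueness, it commutes with base change in $A$.

\subsection{The reciprocity law}

Recall that $u_1<\cdots<u_n$. If $f$ is a polynomial and $y>0$, then $\int_t^\infty f(\tau)e^{-y\tau}d\tau=e^{-yt}\sum_j f^{(j)}(t)/y^{j+1}$. We use this formula as a definition when $y \in \ZZ_{>0}$ and $f \in L[\tau]$. It shows that, for fixed $h$, each $I(i_0,\hdots,i_r)$ is a polynomial with rational coefficients in the $(u_j-u_i)^{-1}$.

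\begin{theo}
\label{recip}
If $\delta$ is classical and of type $u$, and if $x \in N(L)$ and $Z=Z(D(x))$, then
\[ x_{ij}=\sum_{i=i_0<\cdots<i_r=j} (-1)^r \, I(i_0,\hdots,i_r) \cdot Z_{i_0 i_1} \cdots Z_{i_{r-1} i_r}. \]
\end{theo}

\begin{proof}
We have $S=H$. We construct in two ways a matrix $W \in N(\calB[1/t])$ such that
\begin{equation}\label{split}
b\gamma(W)=W(1+Q(Z))b.
\end{equation}
There is at most one such matrix. Indeed, if $W$ and $W'$ satisfy (\ref{split}), the $(i,j)$ entry of $W'W^{-1}$ is killed by $\sigma_{ij}-1$, which is injective on $\calB[1/t]$ if $i<j$.

The first construction uses the differential operator. Let $\Omega(t)=t^He^{Ut}Ze^{-Ut}t^{-H}$, whose $(i,j)$ entry is $Z_{ij}t^{h_i-h_j}e^{-(u_j-u_i)t}$, and let
\[ F(t)=\sum_{r \geq 0}(-1)^r\int_{\tau_1>\cdots>\tau_r>t}\Omega(\tau_1)\cdots\Omega(\tau_r) \, \frac{d\tau_1}{\tau_1}\cdots\frac{d\tau_r}{\tau_r}. \]
Since $h_i>h_j$ for $i<j$, the entry $F_{ij}$ is the product of a polynomial and of $e^{-(u_j-u_i)t}$. The matrix $W=t^{-H}e^{-Ut}Fe^{Ut}t^H$ therefore belongs to $N(L[t,1/t])$. We have $\nabla F=F\Omega$, which means that $\nabla_0 \circ W=W \circ \nabla_Z$ on $\calA[1/t]^n$. Taking exponentials gives (\ref{split}). The right hand side of the formula of the theorem is $F(0)_{ij}$, so we have to show that $F(0)=x$.

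The second construction uses the matrix $w$ of \S\ref{hodge}. In the basis $ew$, we have $G=w^{-1}\delta(c_0)\gamma(w)$. Let $\overline{w}=\delta(p)^{m-M}\iota_M(w)\delta(p)^{M-m}$ and let $g \in N(\calB)$ be as in the definition of $Z$. The matrix $E^{-1}\overline{w}Eg$ satisfies (\ref{split}), and is therefore equal to $W$.

Extend $y \mapsto \zeta^y$ to a character of $\Qp$ with values in $\overline{L}^\times$, and let $\ev : \calB \to \overline{L}\dcroc{t}$ be the $\calA$-algebra homomorphism that sends $[y]$ to $\zeta^ye^{yt}$. We have $\ev(E)=e^{Ut}$ and $\ev(\iota_M(w))=w_\xi(p^{m-M}t)$, where $\xi=\zeta^{p^{m-M}}$. Since $x(\xi)=\eta(p)^{M-m}x\eta(p)^{m-M}$ and $\delta(p)=p^H\eta(p)$, condition (\ref{coset}) gives $\ev(\overline{w}) \in t^{-H}xt^H \cdot N(\overline{L}\dcroc{t})$. It follows that
\[ F=t^He^{Ut}\ev(W)e^{-Ut}t^{-H} \in x \cdot t^H N(\overline{L}\dcroc{t}) t^{-H}. \]
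The elements of $t^H N(\overline{L}\dcroc{t}) t^{-H}$ are congruent to $1$ modulo $t$, so that $F(0)=x$.
\end{proof}

\begin{coro}
\label{compare}
Assume in addition that $n=2$. Let $\varepsilon=\delta_1/\delta_2$ and $\chi=\eta_1/\eta_2$, and write $u_1-u_2=p^vu_0$ with $u_0 \in \Zp^\times$. For all $D \in X(\delta)$, we have
\[ Z(D)=-\frac{\varepsilon(u_1-u_2)}{\chi(u_0)\,G(\chi)} \cdot \Col(D). \]
\end{coro}

\begin{proof}
We have $\chi(c)=\zeta^{-(c-1)(u_1-u_2)}$ on $1+p^\ell\Zp$ and $v<k$, so that $\chi$ has conductor $p^{m-v}$. By theorem \ref{recip}, $Z(D(x))=-(u_2-u_1)^ax/(a-1)!$. We compare this with proposition \ref{gauss}, using $\varepsilon(u_1-u_2)=(u_1-u_2)^a\chi(p)^v\chi(u_0)$.
\end{proof}

\begin{theo}
\label{zbij}
If $\delta$ is a regular parameter of type $u$ with values in $A^\times$, then $Z : X(\delta) \to \nn(A)$ is a bijection.
\end{theo}

\begin{proof}
By lemma \ref{model}, once the upper left block of $Z$ is fixed, $Q(Z)_{in}$ is a linear function of the $Z_{jn}$ with $j \geq i$. The argument of theorem \ref{colbij} then shows that $Z$ is filtered, and we can assume that $n=2$.

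In this case, $Z=\kappa \cdot \Col$ for some $\kappa \in A$ by proposition \ref{ranktwo}. Since both maps commute with base change, $\kappa$ is the pullback of an analytic function on $\calT_u$. On a connected component of $\calT_u$, the restriction of $\delta_i$ to $\Zp^\times$ is $\psi_i(c)\exp(s_i\log c)$, for a fixed character $\psi_i$ of finite order. The classical points whose weights are divisible by $2(p-1)$ are Zariski dense in this component, and $\chi(u_0)G(\chi)$ takes the same nonzero value at all of them. By corollary \ref{compare}, $\kappa$ is a nonzero constant multiple of $\varepsilon(u_1-u_2)$ on the component. It is therefore a unit.
\end{proof}

\section{Applications to Hodge filtrations}

In this chapter, we deduce theorems C and D from the reciprocity law. The first one comes from letting the conductor grow, and the second one from letting the weights vary.

\subsection{Ordinary representations of large conductor}

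We identify the characters $G_{\Qp} \to \OO_L^\times$ with the characters $\varepsilon : \Qp^\times \to \OO_L^\times$, in such a way that the $(\phi,\Gamma)$-module of $\varepsilon$ is $\calR(\varepsilon)$. Let $\calR^{\mathrm{int}}$ be the ring of the elements of $\calR$ whose coefficients lie in $\OO_L$. By the theorem of Cherbonnier and Colmez \cite{CC98}, there is an exact equivalence between the representations of $G_{\Qp}$ on finite free $\OO_L$-modules and the \'etale $(\phi,\Gamma)$-modules over $\calR^{\mathrm{int}}$. In addition, $\cH^1(\Qp,L(\varepsilon))=\cH^1(\calR(\varepsilon))$ by \cite{Li08}. Let $\Lambda(\varepsilon)$ be the image of $\cH^1(\Qp,\OO_L(\varepsilon))$ in this space.

\begin{lemm}
\label{lower}
If $(\delta_1,\delta_2)$ is regular, of type $u$ and has values in $\OO_L^\times$, and if $\varepsilon=\delta_1/\delta_2$, then $\Col(\Lambda(\varepsilon))$ contains $p\OO_L$.
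\end{lemm}

\begin{proof}
Let $q_0 \in \calR^0$ be such that $\widehat{q}_0(y)=\varepsilon(y)/y$ on $\Zp^\times$. The transform of $T^{-j-1}$ is $\binom{-y-1}{j}$, so that $q_0 \in \calR^{\mathrm{int}}$ by Mahler's theorem. If $c \in \Zp^\times$, then $(\varepsilon(c)\gamma_c-1)q_0$ has transform zero, and so belongs to $\OO_L\dcroc{T}$. Its constant term is a cocycle on $\Zp^\times$ with values in $\OO_L(\varepsilon)$. The class of this cocycle is killed by $\varepsilon(c_0)-1$, and hence by $p$, since $|\varepsilon(c_0)-1| \geq \omega$. There is therefore a $q \in pq_0+\OO_L$ such that $(\varepsilon(c)\gamma_c-1)q \in T\OO_L\dcroc{T}$ for all $c$.

The map $\phi$ is topologically nilpotent on $T\OO_L\dcroc{T}$ for the $(p,T)$-adic topology. We can thus define $g_c=(\varepsilon(p)\phi-1)^{-1}(\varepsilon(c)\gamma_c-1)q \in T\OO_L\dcroc{T}$. The matrices
\[ \begin{pmatrix} \varepsilon(p) & q \\ 0 & 1 \end{pmatrix} \quad \text{and} \quad \begin{pmatrix} \varepsilon(c) & g_c \\ 0 & 1 \end{pmatrix} \]
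define an \'etale $(\phi,\Gamma)$-module over $\calR^{\mathrm{int}}$. It gives an element of $\Lambda(\varepsilon)$ whose image by $\Col$ is $\widehat{q}(1)=p$.
\end{proof}

\begin{theo}
\label{limit}
Fix integers $h_1>\cdots>h_n$ and $v,\mu \geq 0$. There is a constant $C$, depending only on $p$, $h$, $v$ and $\mu$, with the following property. Let $\rho : G_{\Qp} \to \mathrm{GL}_n(\OO_L)$ be an upper triangular representation, whose diagonal $\delta$ is classical of weight $h$ and of type $u$, with $\vp(u_i-u_j) \leq v$ for $i \neq j$. Assume that for each $i<n$, the extension of $\delta_{i+1}$ by $\delta_i$ cut out by $\rho$ does not belong to $p^\mu\Lambda(\delta_i/\delta_{i+1})$. The Hodge matrix $x$ of $\rho$ then satisfies
\[ \left| \frac{x_{ij}}{x_{i,i+1} \cdots x_{j-1,j}} - \frac{I(i,i+1,\hdots,j)}{I(i,i+1) \cdots I(j-1,j)} \right| \leq C \cdot p^{-m/2}. \]
\end{theo}

\begin{proof}
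In this proof, $C_1$, $C_2$ and $C_3$ are positive constants that depend only on $p$, $h$, $v$ and $\mu$. Let $D$ be the triangular module of $\rho$ and let $Z=Z(D)$.

We first bound $Z$ from above. The module $D$ has an adapted basis in which $G$ has entries in $\calR^{\mathrm{int}}$. If $f \in \calR^{\mathrm{int}}$, then $\limsup_M |f|_M \leq 1$. Since the $\delta_i(p)$ are units, lemma \ref{iota} shows that the entries of $G_M$ have norm $\leq p^2$ for $M \gg 0$. We now follow the induction in the proof of lemma \ref{normal}. At each step, we apply proposition \ref{key} to a polynomial in the entries of $G_Mb^{-1}$ and in the entries of smaller height of $g$, $b\gamma(g)b^{-1}$ and $\lambda Z$. This polynomial has degree $<n$, and its coefficients are bounded by lemma \ref{model}. The bounds of proposition \ref{key} depend neither on $m$, nor on $M$, nor on $L$. Hence the $|\lambda Z_{ij}|$ are bounded, and $|Z_{ij}| \leq C_1p^{m/2}$ for all $i<j$.

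We next bound $Z_{i,i+1}$ from below. It is the invariant $Z$ of the subquotient $D_{i+1}/D_{i-1}$. By lemma \ref{lower}, we have $|\Col(D_{i+1}/D_{i-1})|>p^{-\mu-1}$. The Gauss sum of a primitive character modulo $p^f$ is divisible by $p^{\lfloor f/2 \rfloor}$, as one sees by summing first over $1+p^{\lceil f/2 \rceil}\Zp$. Corollary \ref{compare} then gives $|Z_{i,i+1}| \geq C_2p^{m/2}$.

Finally, we have $x_{l,l+1}=-I(l,l+1)Z_{l,l+1}$. The numbers $I(i_0,\hdots,i_r)$ and $I(l,l+1)^{-1}$ are fixed polynomials in the $(u_j-u_i)^{\pm 1}$, and are therefore $p$-adically bounded. Divide the formula of theorem \ref{recip} by $x_{i,i+1}\cdots x_{j-1,j}$. The term with $r=j-i$ gives the quotient of integrals in the statement. Each of the other terms has absolute value at most $C_3p^{(r-j+i)m/2} \leq C_3p^{-m/2}$.
\end{proof}

If $\delta_i$ and $\delta_{i+1}$ have distinct reductions, then $\cH^1(\Qp,\OO_L(\delta_i/\delta_{i+1}))$ is torsion free, and a class whose reduction is nonzero is not divisible by $p$. Theorem C therefore follows from the case $\mu=1$.

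Let us make the case $(i,j)=(1,3)$ explicit. Let $a=h_1-h_2$ and $a'=h_2-h_3$, and let $\theta=(u_3-u_2)/(u_3-u_1)$. The change of variables $(u_2-u_1)\tau_1=(1-y)\tau$ and $(u_3-u_2)\tau_2=y\tau$ gives
\begin{equation}\label{beta}
I(1,2,3)=\frac{(a+a'-1)!}{(u_2-u_1)^a(u_3-u_2)^{a'}}\int_0^\theta y^{a'-1}(1-y)^{a-1}dy.
\end{equation}
In theorem \ref{limit}, the ratio $x_{13}/x_{12}x_{23}$ is thus close to the incomplete Beta ratio
\[ \int_0^\theta y^{a'-1}(1-y)^{a-1}dy \ \Big/ \int_0^1 y^{a'-1}(1-y)^{a-1}dy. \]

\begin{rema}
If $\rho$ is the symmetric square of a representation of dimension $2$, then $a=a'$ and we can take $\theta=1/2$. The ratio above is then $1/2$, and this is the exact value of $x_{13}/x_{12}x_{23}$ for the symmetric square of a unipotent matrix.
\end{rema}

\subsection{A density theorem}

If $j=i+1$, the classical points at which $x_{ij}=0$ lie on the divisor $\Col_{ij}=0$ of $\calX$. We now show that the entry $x_{13}$ behaves differently.

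\begin{theo}
\label{dense}
If $n \geq 3$, the set $\Sigma$ of classical points at which $x_{13}=0$ is Zariski dense in $\calX$.
\end{theo}

\begin{proof}
The space $\calX$ is smooth, and each of its connected components meets $\calX|_{\calT_u}$, for any fixed $m$ and $u$. By theorem \ref{zbij}, it is enough to show that an analytic function $f(\delta,Z)$ on $B \times B' \times \nn$ that vanishes on $\Sigma$ is zero. Here $B$ is the closed unit polydisk, with coordinates $s_i$, of a component of $\calT_u$, and $B'$ is a small polydisk in which the $\delta_i(p)$ vary. A point of $B \times B'$ is classical as soon as the $s_i$ are strictly decreasing integers.

By theorem \ref{recip} and (\ref{beta}), a classical point lies in $\Sigma$ if and only if $Z_{13}=\Phi(a,a')Z_{12}Z_{23}$, where
\[ \Phi(a,a')=\frac{I(1,2,3)}{I(1,3)}=(1-\theta)^{-a}\sum_{j=0}^{a-1}\binom{a-1}{j}\frac{(-\theta)^j}{a'+j}. \]
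This condition is invariant under conjugation of $Z$ by diagonal matrices. We can therefore assume that $f$ is an eigenvector for this action, and it is then a polynomial in $Z$. Substitute $Z_{13}=\Phi Z_{12}Z_{23}$, where $\Phi$ is an indeterminate, and take the coefficient of a monomial in the remaining entries. If $f \neq 0$, we obtain analytic functions $f_0,\hdots,f_d$ on $B \times B'$, with $f_d \neq 0$, such that
\[ \sum_{i=0}^d f_i(\delta) \cdot \Phi(a,a')^i=0 \quad \text{for all classical $\delta$.} \]

Fix integers $0 \leq j<a$, and take $s \in \Zp^n$ such that $s_1-s_2=a$ and $s_2-s_3=-j$. It is the $p$-adic limit of a sequence of strictly decreasing $h \in \ZZ^n$ with $h_1-h_2=a$. Along this sequence, $|\Phi(a,a')| \to \infty$, since the rational function $\Phi(a,\cdot)$ has a pole at $-j$. Dividing the relation by $\Phi(a,a')^d$, we see that $f_d$ vanishes on $\{s\} \times B'$. For fixed $j$, this holds for infinitely many $a$, so that $f_d$ vanishes on the hyperplane $s_2-s_3=-j$. As this is true for all $j \geq 0$, we get $f_d=0$, a contradiction.
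\end{proof}

If $\kappa$ is any function on the set of classical parameters such that $\kappa(\delta)x_{13}$ extends to an analytic function on $\calX$, this extension vanishes on $\Sigma$, and hence $\kappa=0$. This finishes the proof of theorem D.

\begin{rema}
If $n=3$, the condition $x_{13}=0$ says that the line $\Fil^{-h_3}$ lies in the plane spanned by the last two eigenvectors of Frobenius. The classical points that admit a critical refinement are therefore Zariski dense in $\calX$. For $n=2$, they are the split points.
\end{rema}

\providecommand{\og}{``}
\providecommand{\fg}{''}

\end{document}
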